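# Tensor categories presented by tilting modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a reductive group in good characteristic $p>0$, with $p>7$ in types $E_7$ and $E_8$. We classify the tensor ideals of morphisms in $\mathsf{Tilt}\,G$ that are kernels of monoidal functors to tensor categories. Equivalently, we classify the tensor categories presented by a quotient of $\mathsf{Tilt}\,G$ and a Grothendieck topology. They correspond to conjugacy classes of homomorphisms $SL_2\to G$, not necessarily completely reducible, equipped with a level and taken up to Frobenius twist. Each of them fibres over a higher Verlinde category. The main tool is a Jacobson–Morozov theorem valid in every characteristic. As an application, every non-zero prime tensor ideal of the oriented Brauer category is the annihilator of an object of a higher Verlinde category over a field extension.

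## Introduction

Let $\mathbf a$ be an additive rigid monoidal category over a field $k$. We call a monoidal functor $P:\mathbf a\to\mathbf T$ to a tensor category a *presentation* if

- **(G)** each object of $\mathbf T$ is a quotient of an object $P(X)$;
- **(F)** each morphism $P(X)\to P(Y)$ lies in the image of $P$ after precomposition with a suitable epimorphism $P(q)$.

Coulembier [Co3, §4.4] showed that a presentation is governed by its kernel $J$. The category $\mathsf{Ind}\,\mathbf T$ is a category of sheaves on $\mathbf a/J$, and every faithful monoidal functor from $\mathbf a/J$ to a tensor category extends uniquely to an exact one on $\mathbf T$. This leaves the problem of finding the kernels. Following Coulembier, Etingof and Ostrik [CEO], a tensor ideal is *of abelian type* if it is the kernel of a monoidal functor to a tensor category over $k$.

The central example is the category $\mathsf{Tilt}\,G$ of tilting modules for a reductive group over an algebraically closed field $k$ of characteristic $p>0$. For $SL_2$ the non-zero tensor ideals form a chain [Co1], and they lead to the higher Verlinde categories $\mathsf{Ver}_{p^n}$ [BEO, Co2]. It was conjectured in [BEO] that all symmetric tensor categories of moderate growth fibre over the union of these. For finite categories this has recently been proved [OA, CF].

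In [CEO] it was proposed to find the ideals of abelian type for other groups $G$, to construct the corresponding tensor categories, and to decide whether they fibre over $\mathsf{Ver}_{p^n}$. That paper classifies the ideals of abelian type for quantum groups, assuming a naturality conjecture that holds in type $A$: they correspond to nilpotent orbits. For algebraic groups, a family of examples was constructed by Newton [Ne]. The conjectures of [AHR] concern the coarser notion of ideals of objects.

We solve the problem for the following groups.

**(∗)** $G$ is a finite product of groups from this list: $GL_N$; $Sp_N$ or $SO_N$ with $p>2$; simply connected of type $G_2$, $F_4$ or $E_6$ with $p>3$; simply connected of type $E_7$ or $E_8$ with $p>7$.

The lattice of tensor ideals depends only on the root system, so the isogeny type is chosen for convenience. For $n\ge1$ and an algebraically closed field $K\supset k$, let $\mathcal H_n(K)$ be the set of homomorphisms $\Psi:SL_{2,K}\to G_K$ whose weights on the Lie algebra $\mathfrak g$ are less than $2p^n$. Precomposition with Frobenius maps $\mathcal H_n$ to $\mathcal H_{n+1}$.

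**Theorem A.** *Let $G$ be as in* (∗).

1. *Restriction along $\Psi\in\mathcal H_n(K)$ induces a symmetric monoidal functor $F_\Psi:\mathsf{Tilt}\,G\to\mathsf{Ver}_{p^n}(K)$. Denote its kernel by $J_\Psi$.*
2. *Every prime tensor ideal in $\mathsf{Tilt}\,G$ is of the form $J_\Psi$, for some $n$ and $K$.*
3. *The assignment $\Psi\mapsto J_\Psi$ is a bijection*
$$\varinjlim_n\ \mathcal H_n(k)/G(k)\ \xrightarrow{\ \sim\ }\ \{\text{tensor ideals of abelian type in }\mathsf{Tilt}\,G\}.$$
4. *For $\Psi\in\mathcal H_n(k)$, the ideal $J_\Psi$ is the kernel of an essentially unique presentation $\mathsf{Tilt}\,G\to\mathbf T_\Psi$, and $\mathbf T_\Psi$ has an exact symmetric monoidal functor to $\mathsf{Ver}_{p^n}$.*

The completely reducible members of $\mathcal H_1$ correspond to orbits of $p$-nilpotent elements, which matches the quantum picture. In general the answer is much richer. It can have continuous parameters, so an ideal of abelian type is determined neither by the objects it contains nor by any character (Example 6.1.2).

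Deligne's universal category in characteristic $p$ can be treated as a consequence.

**Theorem B.** *Let $\mathcal{OB}_\delta$ be the oriented Brauer category over $k$, with $\delta\in k$. Every non-zero prime tensor ideal of $\mathcal{OB}_\delta$ is the kernel of a symmetric monoidal functor to $\mathsf{Ver}_{p^n}(K)$, for some $n$ and some extension $K/k$.*

We do not treat bad primes or the pairs $(E_7,5)$, $(E_7,7)$, $(E_8,7)$, and we do not determine the inclusions between the ideals $J_\Psi$.

Section 1 collects background. In Section 2 we attach a tensor category to each prime ideal and use Euler characteristics to pass to a Frobenius kernel of $G$. In Section 3 we prove that every homomorphism $\mathbb G_a\to G$ degenerates to one that extends to $SL_2$, in any characteristic. We have not found this statement in the literature. Section 4 constructs the functors $F_\Psi$, and Section 5 proves Theorem A. Section 6 contains examples and the proof of Theorem B.

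## 1. Preliminaries

### 1.1. Notation and conventions

**1.1.1.** The field $k$ is algebraically closed of characteristic $p>0$, and all functors are $k$-linear. A **tensor category** is an essentially small $k$-linear abelian rigid monoidal category in which $\mathrm{End}(\mathbf 1)$ is a field. It is **over $k$** if this field is $k$. In a tensor category, $\mathbf 1$ is simple and tensor products of non-zero morphisms are non-zero. Exact monoidal functors between tensor categories are faithful.

**1.1.2.** Tensor ideals are ideals of morphisms. A proper tensor ideal $J$ is **prime** if $f\otimes g\in J$ implies $f\in J$ or $g\in J$. Kernels of monoidal functors to tensor categories are prime. In a rigid symmetric category, a tensor ideal is closed under duals and is determined by its morphisms to $\mathbf 1$, or by those from $\mathbf 1$ [Co1, Theorem 3.1.1].

### 1.2. Tilting modules

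**1.2.1.** Our reference for a connected reductive group $G$ is [Ja]. We write $\nabla(\lambda)$, $L(\lambda)$, $T(\lambda)$ for induced, simple and tilting modules. We write $M^{(n)}$ for a Frobenius twist, $G_n$ for a Frobenius kernel and $\chi_M$ for a character. Tilting modules have no higher extensions and generate the derived category. Hence $K^b(\mathsf{Tilt}\,G)\to D^b(\mathsf{Rep}\,G)$ is a symmetric monoidal equivalence.

**Lemma 1.2.2.** *Let $G'$ and $G''$ be connected reductive, and let $M$ be a $G'\times G''$-module that is tilting over $G'$. Let $\sigma$ be a dominant weight of $G''$ with $\nabla(\sigma)$ simple. Assume $\langle\sigma+\mu,\alpha^\vee\rangle\ge-1$ for all $G''$-weights $\mu$ of $M$ and all simple roots $\alpha$. Then $M\otimes\nabla(\sigma)$ is tilting over $G'\times G''$.*

*Proof.* The module is induced from $M\otimes\sigma$ over $G'\times B''$, for a Borel subgroup $B''$. Over this group, $M$ is filtered by its $G''$-weight spaces $M_\mu$. These are $G'$-summands, hence tilting. By [Ja, II.4.5, II.5.4], the weight $\sigma+\mu$ has no higher induction and induces to $\nabla(\sigma+\mu)$ or $0$. So $M\otimes\nabla(\sigma)$ has a good filtration. The same argument applies to its contravariant dual. ∎

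In particular, if $St_r^G$ denotes the $r$-th Steinberg module, then $M\otimes St^G_r$ is tilting for each $M\in\mathsf{Rep}\,G$ and all large $r$.

### 1.3. The group $SL_2$

**1.3.1.** Let $\iota,y:\mathbb G_a\to SL_2$ be the upper and lower root subgroups. Let $h(c)=\mathrm{diag}(c,c^{-1})$, and let $B$ be the upper Borel subgroup. Fix $n\ge1$ and set
$$S:=St_{n-1}=T(p^{n-1}-1),\qquad q:=e^{\pi i/p^n},\qquad U_n:=(\mathbb G_a)_n.$$
The group algebra of $U_n$ is $kU_n=k[u_0,\dots,u_{n-1}]/(u_i^p)$, where $u_i$ has weight $2p^i$. We put $u:=u_{n-1}$. As a $U_n$-module, $S$ is $kU_n/(u)$, generated in weight $1-p^{n-1}$.

A direct sum of modules $T(m)$ with $m\ge p^n-1$ is called **negligible**. It is a summand of $St_n\otimes Q$ for some tilting module $Q$. So it is projective over $U_n$, and its character vanishes at $q$.

By [BEO, Co2] there is a full symmetric monoidal functor $\mathsf V:\mathsf{Tilt}\,SL_2\to\mathsf{Ver}_{p^n}$ to a tensor category over $k$. Its kernel consists of the morphisms that factor through negligible modules. The object $\mathsf V(S)$ is non-zero, projective and injective.

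**Definition 1.3.2.** A module $M\in\mathsf{Rep}\,SL_2$ is **$n$-tilting** if $S\otimes M$ is tilting.

**Lemma 1.3.3.**

1. *The $n$-tilting modules are closed under tensor products, duals, summands and extensions. They include the $(n-1)$-tilting modules, and $T^{(n-1)}$ for $T$ tilting.*
2. *If $Y$ and $M\otimes Y$ are $n$-tilting and $\chi_Y(q)\neq0$, then $M$ is $n$-tilting.*
3. *The functor $\mathsf V$ extends to a symmetric monoidal functor on $n$-tilting modules.*
4. *Let $f:\mathbf 1\to M$ with $M$ $n$-tilting. If $\mathsf V(f)\ne0$, then $S\otimes f$ is a split monomorphism. Otherwise $S\otimes f$ factors through a negligible module.*

*Proof.* Let $j:S\to Q$ be a morphism of tilting modules with $\mathsf V(j)$ a monomorphism. Then $\mathsf V(j)$ has a retraction, which lifts by fullness. Since $S$ is simple, $j$ splits.

Hence $S$ is a summand of $S\otimes Q\otimes Q^*$ for every non-negligible tilting module $Q$. So $M$ is $n$-tilting as soon as $Q\otimes M$ is tilting for one such $Q$. This gives (2), with $Q=S\otimes Y$. It also gives (1), using [Ja, II.E.9] for $T^{(n-1)}$.

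For (3), apply $\mathsf V$ to complexes to obtain a monoidal functor $D^b(\mathsf{Rep}\,SL_2)\to D^b(\mathsf{Ver}_{p^n})$. By the Künneth formula, it sends $n$-tilting modules to objects in degree zero. Part (4) follows from the first paragraph and the description of the kernel. ∎

### 1.4. One-parameter subgroups

**1.4.1. Supports.** Let $M$ be a $G_n$-module of any dimension, and let $x:U_{n,K}\to G_K$ be a homomorphism over an algebraically closed extension $K$. We say $M$ is **supported at $x$** if $x^*M_K$ is not free over $K[u]/(u^p)$. We need three facts.

- **(S1)** $M$ is projective if and only if it is supported at no non-trivial $x$, over any $K$ [Pe].
- **(S2)** A $U_n$-module $N$ is free over $k[u]/(u^p)$ if and only if $S\otimes N$ is projective. This combines (S1) for $U_n$ with the tensor product property of supports [Pe], since the support of $S$ is the line given by $u$.
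- **(S3)** For $x$ defined over $k$, there is a finite-dimensional $G_n$-module $M_0$ such that the $k$-points of the support of $\mathrm{End}_k(M_0)$ are exactly the maps $s\mapsto x(cs)$, $c\in k$ [SFB2, §7].

**1.4.2. Optimal homomorphisms.** Let $G$ be as in (∗). We use McNinch's optimal homomorphisms $\phi:SL_2\to G$ [Mc], the trivial one included.

- **(O1)** Their weights are at most $2p-2$ on $\mathfrak g$, and at most $p-1$ on the natural module of a classical group. For a simple group in very good characteristic, the bound on $\mathfrak g$ characterises them, and $\phi^*\mathfrak g$ is tilting [Se, Theorem 1.1], [Mc, §8]. A homomorphism that is optimal in a Levi subgroup is optimal in the whole group [MT, §2].
- **(O2)** Every $G$-completely reducible homomorphism $SL_2\to G$ is a product $\prod_{i\geq 0}\phi_i\circ\mathrm{Fr}^i$, with the $\phi_i$ optimal and commuting [MT, Theorems 1 and 39].
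- **(O3)** Every homomorphism $U_n\to G$ is the restriction of a product $s\mapsto\prod_{i<n}\phi_i(\iota(s^{p^i}))$ of commuting homomorphisms $\mathbb G_a\to G$, with the $\phi_i$ optimal [SFB1, So].

## 2. Prime ideals and presentations

In this section $G$ is as in (∗), and $J$ is a prime tensor ideal in $\mathsf{Tilt}\,G$.

### 2.1. The tensor category of a prime ideal

**Theorem 2.1.1.** *There is a symmetric tensor category $\mathbf T_J$, with objects of finite length, and a symmetric presentation $Z:\mathsf{Tilt}\,G\to\mathbf T_J$ with kernel $J$.*

Set $\mathbf b=\mathsf{Tilt}\,G/J$. The proof rests on a form of Cramer's rule. Related arguments appear in [OS] in characteristic zero and in [CEOP] for subcategories of $\mathsf{Rep}\,G$. Relations among permutations are used in a similar spirit in [EP].

**Lemma 2.1.2.** *For $f:X\to Y$ in $\mathbf b$, there are a non-zero $v:A\to\mathbf 1$ and a morphism $g:A\otimes Y\to X$ with $v\otimes f=f\circ g\circ(A\otimes f)$.*

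*Proof.* Consider the morphisms $v:A\to A'$ for which $v\otimes f$ has the form $(A'\otimes f)\circ g\circ(A\otimes f)$. They form a tensor ideal, and it suffices to show that this ideal is non-zero.

Let $d\geq 1$ be minimal such that $a\circ f^{\otimes d}=0$ for some non-zero $a\in k\mathfrak S_d$. It exists, since large antisymmetrisers vanish on powers of $Y$. We may assume that the identity occurs in $a$. Write $a=a_0+a_1$, where $0\ne a_0\in k\mathfrak S_{d-1}$ and $a_1$ involves only permutations that move $d$. By minimality, $v:=a_0\circ f^{\otimes(d-1)}$ is non-zero, and $v\otimes f=-a_1\circ f^{\otimes d}$.

If $\sigma$ moves $d$, the last input and the last output of $\sigma\circ f^{\otimes d}$ lie on different strands. Each of these strands carries a copy of $f$. So $\sigma\circ f^{\otimes d}$ has the required form. ∎

*Proof of Theorem 2.1.1.* Every non-zero $v:A\to\mathbf 1$ in $\mathbf b$ is an epimorphism, because $w\circ v=w\otimes v$ for $w:\mathbf 1\to Y$. Let $\mathbf C$ be the category of sheaves on $\mathbf b$ for the topology defined by all such $v$. By [Co3, Lemma 4.3.1, Proposition 4.3.6], it is a closed symmetric Grothendieck category, and $Z:\mathbf b\to\mathbf C$ is faithful, symmetric monoidal and satisfies (F). Moreover, the objects $ZX$ are compact generators and each $Zv$ is an epimorphism.

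For $f,v,g$ as in Lemma 2.1.2, set $e=v\otimes X-g\circ(A\otimes f)$. Then $f\circ e=0$. For every $M\in\mathbf C$, the sequence
$$Z(A\otimes X)\otimes M\xrightarrow{Ze\otimes M}ZX\otimes M\xrightarrow{Zf\otimes M}ZY\otimes M$$
is exact. Indeed, if $N$ is the kernel of the second map, the first map restricts to the epimorphism $Zv\otimes N:ZA\otimes N\to N$.

By (F), a finitely generated subobject of $ZY$ is the image of some $Zf$. It is thus isomorphic to $\mathrm{coker}\,Ze$, which is compact. So $\mathbf C$ is locally coherent, and its compact objects form an abelian monoidal subcategory $\mathbf T_J$. Each of them is of the form $\mathrm{coker}\,Zf$.

Iterating $f\mapsto e$ resolves such an object by rigid objects, and the resolution stays exact after tensoring with any $M$. Hence the tensor product on $\mathbf T_J$ is exact. It follows that $\mathrm{coker}\,Zf$ has dual $\ker Z(f^*)$, see [BEO, §2]. A non-zero subobject of $\mathbf 1$ contains the image of a non-zero $Zv$, so $\mathbf 1$ is simple. Thus $\mathbf T_J$ is a tensor category and $Z$ is a presentation.

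Finally, suppose $ZT$ has a filtration with non-zero quotients $Y_1,\dots,Y_d$. The associated graded object of $(ZT)^{\otimes d}$ has the summand $\bigoplus_{\sigma\in\mathfrak S_d}Y_{\sigma1}\otimes\cdots\otimes Y_{\sigma d}$, on which the antisymmetriser is non-zero. So $d\le\dim_kT$. ∎

**2.1.3.** By [Co3, Corollary 4.4.4], every monoidal functor from $\mathsf{Tilt}\,G$ to a tensor category with kernel $J$ factors through an exact monoidal functor on $\mathbf T_J$. In particular, a presentation is determined by its kernel. Also, $J$ is of abelian type if and only if $\mathbf T_J$ is over $k$.

### 2.2. Passing to a Frobenius kernel

**2.2.1.** Applying $Z$ to complexes of tilting modules and taking cohomology gives a homological functor $\mathsf H$ from $D^b(\mathsf{Rep}\,G)$ to graded objects of $\mathbf T_J$. It is monoidal by the Künneth formula. We view $z\in H^1(G,N)$ as a morphism $\mathbf 1\to N[1]$.

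**Proposition 2.2.2.** *There is $n\ge1$, depending only on $J$, with the following property. If $z\in H^1(G,N)$ satisfies $\mathsf H(z)\ne0$, then there are $K$ and $x:U_{n,K}\to G_K$ such that $S\otimes x^*z^{\otimes a}$ is non-zero in the stable category of $U_{n,K}$, for all $a\geq 1$.*

*Proof. Step 1: the choice of $n$.* The Euler characteristic of $\mathsf H$ is a ring homomorphism $\mathbb C\otimes K_0(\mathsf{Rep}\,G)\to\mathbb C\otimes K_0(\mathbf T_J)$. The target is non-zero, because objects have finite length. So the kernel lies in a maximal ideal, which is given by a point $t$ of the complex maximal torus. Thus $\chi_M(t)\neq0$ implies $\mathsf H(M)\ne0$.

Choose $n$ such that for no root $\alpha$ the number $\alpha(t)$ has order $p^j$ with $j>n$. Up to a non-zero factor, the character of $(St_r^G)^{(n)}$ at $t$ is
$$\prod_{\alpha>0}\ \sum_{0\le i<p^r}\alpha(t)^{ip^n}\ \neq\ 0 .$$
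So $\mathsf H((St^G_r)^{(n)})\ne0$ for all $r$.

*Step 2: no power $z^{\otimes a}$ vanishes on $G_n$.* Restriction to $G_n$ is the map
$$H^a(G,N^{\otimes a})\to H^a(G,N^{\otimes a}\otimes k[G]^{(n)}).$$
Suppose it kills $z^{\otimes a}$. Then we can replace $k[G]$ by a finite-dimensional submodule $W$ containing the constants. For large $r$, the module $St^G_r\otimes(W/k)$ is tilting, so $St^G_r\to St^G_r\otimes W$ splits. Hence $z^{\otimes a}\otimes(St^G_r)^{(n)}=0$. This is impossible, since $\mathsf H$ sends it to a tensor product of non-zero morphisms.

*Step 3.* In the stable category of all $G_n$-modules, let $M$ be the homotopy colimit of
$$\mathbf 1\to N[1]\to N^{\otimes2}[2]\to\cdots,$$
with maps given by $z$. By Step 2 and compactness of $\mathbf 1$, we have $M\neq0$. By (S1), $M$ is supported at some non-trivial $x$.

By (S1) and (S2), the functor $S\otimes x^*(-)$ descends to stable categories and does not kill $M$. It preserves homotopy colimits. If $S\otimes x^*z^{\otimes a}$ were zero, it would kill every $a$-fold composite in the diagram, and therefore $M$. ∎

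## 3. A Jacobson–Morozov theorem

### 3.1. Degenerating one-parameter subgroups

**Theorem 3.1.1.** *Let $G$ be any connected reductive group over an algebraically closed field, and let $x:\mathbb G_a\to G$ be a homomorphism. There is a homomorphism $\Psi:SL_2\to G$ such that, with $\lambda=\Psi\circ h$,*
$$\Psi(\iota(s))=\lim_{c\to0}\ \lambda(c)\,x(c^{-2}s)\,\lambda(c)^{-1}.$$

We then say that $x$ **degenerates to** $\Psi$. For $GL(V)$ in characteristic zero, $\lambda$ gives the monodromy filtration of $\log x(1)$.

We will read off $\lambda$ from the Cartan decomposition of $x(z^{-1})\in G(k((z)))$. It provides a cocharacter $\lambda$ and $a,b\in G(k[[z]])$ with
$$x(z^{-1})=a(z)\,\lambda(z)^{-1}\,b(z).\tag{1}$$
Fix a closed embedding $G\subset GL(V)$, and grade $\mathrm{End}(V)$ by conjugation with $\lambda$.

**Lemma 3.1.2.** *For any decomposition* (1):

1. *the coefficient of $z^m$ in $a(0)^{-1}a(z)$ has weights $\ge-2m$;*
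2. *the coefficient of $s^m$ in $b(0)x(s)b(0)^{-1}$ has weights $\le-2m$.*

*Proof.* Let $\tau$ be a variable and set $z'=z-\tau z^2$. Then $1/z'-1/z=\tau/(1-\tau z)$. Computing $x(1/z)^{-1}x(1/z')$ from (1) gives
$$\lambda(z)\,a(z)^{-1}a(z')\,\lambda(z)^{-1}=b(z)\;x\!\left(\frac{\tau}{1-\tau z}\right)b(z')^{-1}\,\lambda(1-\tau z).$$
The right-hand side lies in $G(k[\tau][[z]])$, and its value at $z=0$ is $b(0)x(\tau)b(0)^{-1}$.

Write $a(z)^{-1}a(z+\epsilon)=\sum_mA_m(z)\epsilon^m$, and let $A_m^j$ be the component of $A_m$ of weight $j$. On the left-hand side, the weight $j$ part of the coefficient of $\tau^m$ is $(-1)^mz^{2m+j}A^j_m(z)$. For $j<-2m$, the absence of poles forces $A_m^j(0)=0$, which is part 1. For $j>-2m$, the value at $z=0$ is zero, which is part 2. ∎

*Proof of Theorem 3.1.1.* After conjugating $\lambda$ we may assume $a(0)=1$. Apply Lemma 3.1.2(2) to the homomorphism $s\mapsto x(-s)$ and the inverse of (1). It shows that the coefficient of $s^m$ in $x(s)$ has weights $\ge2m$. Together with Lemma 3.1.2(1), this means that
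$$x_c(s):=\lambda(c)x(c^{-2}s)\lambda(c)^{-1},\qquad a_c(z):=\lambda(c)a(c^2z)\lambda(c)^{-1}$$
extend to $c=0$.

The $m$-th coefficients of $x_0$ and $a_0$ have weights exactly $2m$ and $-2m$. So $\beta(h(c)\iota(s)):=\lambda(c)x_0(s)$ defines a homomorphism $B\to G$. Also $a_0\in G(k[z])$, and $\lambda(z)a_0(z)\lambda(z)^{-1}=a_0(z^{-1})$.

For $c\neq0$, equation (1) gives
$$\lambda(z)\,a_c(z)^{-1}x_c(z^{-1})=\lambda(c)^{-1}b(c^2z)\lambda(c)^{-1}.$$
So the left-hand side, an element of $G(k[c]((z)))$, involves no negative powers of $z$. Setting $c=0$, we find
$$\kappa(z):=a_0(z^{-1})^{-1}\,\lambda(z)\,x_0(z^{-1})\ \in\ G(k[z]).$$

Let $w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$. The open sets $y(\mathbb G_a)B$ and $\iota(\mathbb G_a)wB$ cover $SL_2$, and $y(z)=\iota(z^{-1})\,w\,h(z)\,\iota(z^{-1})$. Hence the formulas
$$\psi(y(z)g)=\kappa(z)\beta(g),\qquad\psi(\iota(s)wg)=a_0(s)^{-1}\beta(g),\qquad g\in B,$$
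agree on the overlap and define a morphism $\psi:SL_2\to G$.

Put $\Psi=\psi(1)^{-1}\psi$, which restricts to $\beta$ on $B$. For fixed $g\in SL_2$, the morphism $g'\mapsto\Psi(gg')\Psi(g')^{-1}$ factors through $SL_2/B=\mathbb P^1$. It is therefore constant, equal to $\Psi(g)$. So $\Psi$ is a homomorphism. ∎

### 3.2. Rigidity of tilting modules

**Lemma 3.2.1.** *Let $Q$ be a tilting $SL_2$-module, and let $\rho_0$ be the action of $\mathbb G_a$ through $\iota$. Let $\rho$ be a second action of $\mathbb G_a$ on $Q$. Assume that, for each $m$, the coefficient of $s^m$ in $\rho(s)-\rho_0(s)$ has weights $>2m$. Then there is an isomorphism $\gamma:(Q,\rho)\to(Q,\rho_0)$ such that $\gamma-1$ has positive weights.*

*Proof.* Let $i\ge1$ be minimal such that, for some $m$, the $m$-th coefficient has a non-zero component $\delta_m$ of weight $2m+i$. Then $(\sum_m\delta_ms^m)\rho_0(s)^{-1}$ is a cocycle of weight $i$ on $\mathbb G_a$ with values in $\mathrm{End}\,Q$. The weight $i$ part of $H^1(\mathbb G_a,\mathrm{End}\,Q)$ is
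$$H^1(B,\mathrm{End}\,Q\otimes k_{-i})=H^1(SL_2,\mathrm{End}\,Q\otimes\nabla(i))=0.$$
Here we use Kempf's vanishing theorem for the upper Borel subgroup, and the good filtration of $\mathrm{End}\,Q\otimes\nabla(i)$.

So conjugating $\rho$ by $1+\epsilon$, for a suitable $\epsilon$ of weight $i$, increases $i$. The process ends because the weights of $\mathrm{End}\,Q$ are bounded. ∎

## 4. Functors to higher Verlinde categories

From now on $G$ is as in (∗). All results of this section apply equally over any algebraically closed extension of $k$.

### 4.1. Restricting tilting modules

**Theorem 4.1.1.** *For $\Psi\in\mathcal H_n(k)$ and $T\in\mathsf{Tilt}\,G$, the module $\Psi^*T$ is $n$-tilting.*

We need one lemma for the classical groups and one for the exceptional groups.

**Lemma 4.1.2.** *Let $V$ be an $SL_2$-module with weights less than $p^n$. Then every tilting $GL(V)$-module restricts to an $n$-tilting module.*

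*Proof.* Up to powers of the determinant, each indecomposable tilting module is a summand of a tensor product of exterior powers. So it suffices to treat $\Lambda^iV$. This is filtered by tensor products of exterior powers of the composition factors of $V$, so we may take $V$ simple. Then $V=L^{(n-1)}\otimes W$, where $L$ is simple of highest weight less than $p$, and $W$ has weights less than $p^{n-1}$.

Each $\Lambda^iL$ is tilting: it is a summand of $L^{\otimes i}$ for $i<p$, and trivial or zero otherwise. This settles $n=1$, and we proceed by induction.

The $SL_2\times GL(W)$-module $\Lambda^i(L\otimes W)$ is tilting over $SL_2$. Its $GL(W)$-weights have entries between $0$ and $p$. By Lemma 1.2.2, its tensor product with $Y=St_1^{GL(W)}$ is tilting for the product group. It is thus a sum of modules $T'\boxtimes T''$ with both factors tilting. By induction and Lemma 1.3.3(1), the $SL_2$-modules $Y$ and $\Lambda^iV\otimes Y$ are $n$-tilting.

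Let $w_a$ be the weights of $W$. Up to a power of $q$, we have
$$\chi_Y(q)=\prod_{a<b}\ \sum_{0\le j<p}q^{j(w_a-w_b)}.$$
This is non-zero, since $|w_a-w_b|<2p^{n-1}$. Now apply Lemma 1.3.3(2). ∎

For $G$ of type $G_2,F_4,E_6,E_7$, let $V$ be a simple module of dimension $7,26,27,56$ respectively. In type $E_8$, let $V=\mathfrak g$. Under (∗), both $V$ and $\mathfrak g$ are tilting. The method of the next lemma is that of [HM, JMW].

**Lemma 4.1.3.** *For $G$ exceptional, each indecomposable tilting module is a summand of a tensor product of copies of $\mathfrak g$, $V$ and $V^*$.*

*Proof.* It suffices to obtain $T(\omega_i)$ for the fundamental weights, which we number as in Bourbaki. For $j<p$, we may use the functors $\Lambda^j$ and $\mathrm{Sym}^j$. The following modules have the indicated maximal weights.

- $G_2$: $V$ and $\mathfrak g$ give both fundamental weights.
- $F_4$: $\mathfrak g,\Lambda^2\mathfrak g,\Lambda^2V,V$ give $\omega_1,\omega_2,\omega_3,\omega_4$.
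- $E_6$: $V,V^*,\mathfrak g$ and their exterior squares give all six.
- $E_7$: $\mathfrak g,\Lambda^2\mathfrak g$ give $\omega_1,\omega_3$, and $\Lambda^jV$ gives $\omega_{8-j}$ for $1\le j\le4$.
- $E_8$: $\Lambda^j\mathfrak g$ gives $\omega_{9-j}$ for $1\le j\le5$.

For the remaining weights, put $c(\mu)=(\mu,\mu+2\rho)$, with roots of squared length $2$. By the linkage principle, the values of $c$ on weights in one block differ by multiples of $2p$. Recall that $p>7$.

In type $E_7$, the Weyl factors of $V\otimes\mathfrak g$ have highest weights $\omega_1+\omega_7>\omega_2>\omega_7$. Since $c(\omega_1+\omega_7)-c(\omega_2)=14$, the module $T(\omega_2)$ is a summand.

In type $E_8$, the Weyl factors of $\mathrm{Sym}^2\mathfrak g$ have highest weights $2\omega_8,\omega_1,0$, with $c=124,96,0$. So $T(\omega_1)=\nabla(\omega_1)$ is a summand, and its exterior square gives $\omega_3$. The Weyl factors of $T(\omega_1)\otimes\mathfrak g$ have highest weights $\omega_1+\omega_8>\omega_2>\omega_7>\omega_1>\omega_8$. Since $c(\omega_1+\omega_8)-c(\omega_2)=16$, we also obtain $T(\omega_2)$. ∎

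*Proof of Theorem 4.1.1.* We may assume that $G$ has a single factor. Choose a minimal parabolic subgroup containing the image of $\Psi$ and project to a Levi factor. The result $\Phi$ is $G$-completely reducible, and $\Phi^*T$ is an associated graded module of $\Psi^*T$. So it suffices to treat $\Phi$.

By (O2), $\Phi=\prod_i\phi_i\circ\mathrm{Fr}^i$. A non-trivial $\phi_i$ produces the weight $2p^i$ in $\Phi^*\mathfrak g$, so only $i<n$ occur.

Let $G$ be classical, with natural module $V$. By (O1), the weights of $\Phi^*V$ are less than $p^n$. The modules $\Lambda^iV$ are tilting for $G$ [Br, §3]. Their maximal weights, together with $\det^{-1}$, generate the dominant weights. So $T$ is a summand of the restriction of a tilting $GL(V)$-module, and Lemma 4.1.2 applies.

Let $G$ be exceptional, and let $M$ be $\mathfrak g$ or $V$. We claim that $\phi_i^*M$ is tilting, with weights at most $2p-2$. For $\mathfrak g$ this is (O1). In types $G_2,F_4,E_6,E_7$, the module $V$ is a summand of the Lie algebra of an overgroup of type $B_3,E_6,E_7,E_8$ respectively, for which $p$ is very good. By (O1), $\phi_i$ remains optimal there. In the first two cases this holds because the non-zero weights of $V$ are roots of $G$. In the last two it holds because $G$ is the derived group of a Levi subgroup. This proves the claim.

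Let $SL_2\times SL_2$ act on $M$ through $\phi_{n-1}$ and $\prod_{i<n-1}\phi_i\circ\mathrm{Fr}^i$. The weights of the second factor are at most $2p^{n-1}-2$ in absolute value. By Lemma 1.2.2, $M\otimes Y$ is tilting for the product group, where $Y=\nabla(2p^{n-1}-1)$ is a simple tilting module for the second factor. Restricting along $(\mathrm{Fr}^{n-1},\mathrm{id})$, we find that $\Phi^*M\otimes Y$ is $n$-tilting. Since $p>2$, we have $\chi_Y(q)\ne0$. So $\Phi^*M$ is $n$-tilting, and Lemma 4.1.3 completes the proof. ∎

**4.1.4.** We can now define $F_\Psi=\mathsf V\circ\Psi^*$ and $J_\Psi=\ker F_\Psi$. By Lemma 1.3.3(4), a morphism $f:\mathbf 1\to T$ lies outside $J_\Psi$ if and only if $S\otimes\Psi^*f$ is a split monomorphism.

The ideal $J_\Psi$ is unchanged when $\Psi\in\mathcal H_n$ is replaced by $\Psi\circ\mathrm{Fr}\in\mathcal H_{n+1}$. Indeed, $St_1\otimes T(m)^{(1)}=T(pm+p-1)$. So the functor $St_1\otimes(-)^{(1)}$ carries each alternative of Lemma 1.3.3(4) for $n$ to the same alternative for $n+1$.

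### 4.2. Comparison with the stable category

Here "stably" refers to the stable category of $U_n$.

**Lemma 4.2.1.** *Assume that $x:\mathbb G_a\to G$ degenerates to $\Psi\in\mathcal H_n(k)$. Let $f:\mathbf 1\to T$ be a morphism in $\mathsf{Tilt}\,G$.*

1. *If $f\notin J_\Psi$, then $S\otimes x^*f$ is a split monomorphism.*
2. *If $f\in J_\Psi$, then $S\otimes x^*f^{\otimes a}$ is stably zero for large $a$.*

*Proof.* Apply Lemma 3.2.1 to $Q=S\otimes\Psi^*T$ and the action $\iota\otimes x$. The resulting isomorphism $S\otimes x^*T\to Q$ turns $S\otimes x^*f$ into $f_0+f_+$. Here $f_0=S\otimes\Psi^*f$, and $f_+:S\to Q$ is a $\mathbb G_a$-morphism with positive weights.

In case 1, $f_0$ has an $SL_2$-equivariant retraction $r$. Then $r\circ(f_0+f_+)=1+r\circ f_+$ is invertible.

In case 2, $f_0$ is stably zero. So $(f_0+f_+)^{\otimes a}$ is stably equal to $f_+^{\otimes a}:S^{\otimes a}\to Q^{\otimes a}$, which raises weights by at least $a$. Source and target are tilting. Their non-negligible indecomposable summands have weights strictly between $-p^n$ and $p^n$, and the other summands are projective over $U_n$. So this map is stably zero for $a\geq 2p^n$. Finally, $S$ is a summand of $S^{\otimes a}$ for $a$ odd. ∎

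**Lemma 4.2.2.** *Let $\Psi\in\mathcal H_n(k)$. Let $\alpha$ be a morphism in $K^b(\mathsf{Tilt}\,G)$ with source or target $\mathbf 1$, such that $H^0F_\Psi(\alpha)=0$. Then $S\otimes\Psi^*\alpha$ is stably zero.*

*Proof.* By duality, we may take $\alpha:\mathbf 1\to M$. Then $Q=S\otimes\Psi^*M$ is a complex of tilting modules, and $S\otimes\Psi^*\alpha$ is given by a morphism $\beta:S\to Q^0$. By assumption, $\mathsf V(\beta)$ lands in the image of $\mathsf V(Q^{-1})$. Since $\mathsf V(S)$ is projective and $\mathsf V$ is full, we can arrange $\mathsf V(\beta)=0$ by a homotopy. Then $\beta$ factors through a negligible module.

We work in the stable category of $U_n$-modules graded by weight. Consider the triangle $Q^{>0}\to Q\to Q^{\le0}$ of naive truncations. The composite $S\to Q^{\le0}$ factors through $\beta$, so it vanishes. It remains to show that there are no non-zero stable maps $S[j]\to Q^j$ for $j>0$.

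Up to a shift in weight, $S[j]$ is $kU_n/(u^{p-1})$ for $j$ odd and $kU_n/(u)$ for $j$ even. For $j>0$, its generator has weight at most
$$1-p^{n-1}-2(p-1)p^{n-1}\le1-p^n.$$
The non-negligible indecomposable summands of $Q^j$ have weights at least $2-p^n$. So all such maps are stably zero. ∎

## 5. The classification

### 5.1. Existence

**Theorem 5.1.1.** *Every prime tensor ideal $J$ in $\mathsf{Tilt}\,G$ equals $J_\Psi$ for some $n$, some $K$ and some $\Psi\in\mathcal H_n(K)$.*

*Proof.* For $J=0$, take $\Psi$ trivial. Otherwise, fix $n$ as in Proposition 2.2.2. Let $f:T\to\mathbf 1$ be a non-zero morphism in $J$, and let $g:\mathbf 1\to T'$ be a morphism outside $J$. We first find $\Psi\in\mathcal H_n(K)$ with $f\in J_\Psi$ and $g\notin J_\Psi$.

Let $\zeta\in H^1(G,\ker f)$ be the class of the extension defined by $f$. Since $\mathsf H(f)=0$, we have $\mathsf H(\zeta)\ne0$. So Proposition 2.2.2 applies to $z=\zeta\otimes g$ and yields a homomorphism $x:U_{n,K}\to G_K$.

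Extend $x$ to $\mathbb G_a$ as in (O3). By (O1), the polynomial $\mathrm{Ad}\,x(s)$ has degree at most $2p^n-2$. By Theorem 3.1.1, $x$ degenerates to some $\Psi$, and the same bound holds for $\mathrm{Ad}\,\Psi(\iota(s))$. Since $\iota(s)$ has degree $m$ on $L(m)$, we get $\Psi\in\mathcal H_n(K)$.

If $f\notin J_\Psi$, the dual of Lemma 4.2.1(1) gives $S\otimes x^*\zeta=0$. If $g\in J_\Psi$, then $S\otimes x^*g^{\otimes a}$ is stably zero for some $a$, by Lemma 4.2.1(2). Either conclusion contradicts the choice of $x$.

We now vary $f$ and $g$. The weights of members of $\mathcal H_n$ on a fixed faithful $G$-module are bounded, and so are the degrees of their matrix coefficients. Thus $\mathcal H_n$ is a constructible subset of an affine space over $k$. By 4.1.4 and Chevalley's theorem, the conditions $f\in J_\Psi$ and $g\notin J_\Psi$ are constructible.

Any finite set of such conditions, with the $f$'s in $J$ and the $g$'s outside $J$, can be satisfied. Indeed, combine the $f$'s into a map from a direct sum, take the tensor product of the $g$'s, and apply the above. The constructible topology is compact, so some point of $\mathcal H_n$ satisfies all the conditions. For this point, $J_\Psi=J$. ∎

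### 5.2. Uniqueness

**Theorem 5.2.1.** *If $\Psi,\Psi'\in\mathcal H_n(k)$ satisfy $J_\Psi=J_{\Psi'}$, then they are conjugate under $G(k)$.*

Write $x_\Psi$ for the restriction of $\Psi\circ\iota$ to $U_n$. We first show that $J_\Psi$ knows which algebras are supported at $x_\Psi$.

**Lemma 5.2.2.** *Let $A$ be a non-zero unital algebra with a rational $G$-action. Whether $A$ is supported at $x_\Psi$ depends only on $J_\Psi$.*

*Proof.* For a finite-dimensional submodule $W\subset A$ containing the unit, let $\eta_W:\mathbf 1\to W$ be the inclusion, viewed in $K^b(\mathsf{Tilt}\,G)$. By 2.1.3, $F_\Psi$ is the composite of $Z$ with an exact faithful functor. So the vanishing of $H^0F_\Psi(\eta_W)$ depends only on $J_\Psi$.

Suppose it vanishes for some $W$. By Lemma 4.2.2, $S\to S\otimes A$ is stably zero. After tensoring with $A$, this map is split by multiplication. So $S\otimes A$ is projective over $U_n$.

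Suppose it vanishes for no $W$. Complete $\eta_W$ to a triangle $C\xrightarrow{\xi}\mathbf 1\to W$. Since $H^0F_\Psi(\eta_W)$ is a monomorphism, we have $H^0F_\Psi(\xi)=0$. By Lemma 4.2.2, $S\to S\otimes W$ is stably a split monomorphism. As $S$ is finite-dimensional and not projective, $S\to S\otimes A$ is stably non-zero. So $S\otimes A$ is not projective.

The lemma now follows from (S2). ∎

**Lemma 5.2.3.** *If $\Psi,\Psi'\in\mathcal H_n(k)$ satisfy $x_\Psi=x_{\Psi'}$, then they are conjugate.*

*Proof.* Put $x=x_\Psi$, $\lambda=\Psi\circ h$ and $\lambda'=\Psi'\circ h$. The map $\Psi\circ\iota$ takes values in the product of the root subgroups with $\langle\alpha,\lambda\rangle>0$. Its $\alpha$-coordinate is zero or a multiple of $s^{\langle\alpha,\lambda\rangle/2}$, and this exponent is less than $p^n$. So $\lambda$ and $x$ determine $\Psi$ on $B$. They then determine $\Psi$, since $SL_2/B$ is complete. In particular, whatever centralises $\lambda$ and $x$ centralises $\Psi$.

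The pairs $(g,c)\in G\times\mathbb G_m$ with $gx(s)g^{-1}=x(c^2s)$ form an algebraic group. It is the product of the centraliser of $x$ and the image of $(\lambda',\mathrm{id})$, and it contains the image of $(\lambda,\mathrm{id})$. By conjugacy of maximal tori, we may therefore assume that $\lambda$ and $\lambda'$ commute.

Then $\mu=\lambda'-\lambda$ centralises both $\Psi$ and $\Psi'$. Conjugation by $\Psi(w)$ sends $\mu+\lambda$ to $\mu-\lambda$. So $\mu$ is orthogonal to $\lambda$, for a positive definite Weyl group invariant form. Likewise $\mu$ is orthogonal to $\lambda'$. Hence $\mu=0$ and $\Psi=\Psi'$. ∎

*Proof of Theorem 5.2.1.* Take $M_0$ as in (S3) for $x_{\Psi'}$, and set $A=\mathrm{Ind}_{G_n}^G\mathrm{End}_k(M_0)$. This is a finitely generated projective module over the regular ring $k[G/G_n]$, and $G_n$ acts linearly over that ring. The fibres at $k$-points are the $G(k)$-conjugates of $\mathrm{End}_k(M_0)$.

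For $x:U_n\to G$, the module $x^*A$ is free over $k[u]/(u^p)$ if and only if the periodic complex with differentials $u$ and $u^{p-1}$ is exact. Over a regular ring of finite dimension, a complex of finitely generated projective modules is exact if and only if all its closed fibres are. So $A$ is supported at $x$ if and only if $x$ is conjugate to $s\mapsto x_{\Psi'}(cs)$ for some $c\in k$. For $c\neq0$, this map is conjugate to $x_{\Psi'}$.

By Lemma 5.2.2, $x_\Psi$ is therefore trivial or conjugate to $x_{\Psi'}$. The same holds with the roles reversed, so the two are conjugate in every case. Now apply Lemma 5.2.3. ∎

### 5.3. Proof of Theorem A

Part 1 is 4.1.4, and part 2 is Theorem 5.1.1. Part 4 follows from Theorem 2.1.1 and 2.1.3. The induced functor is symmetric because $F_\Psi$ is, and every object is a quotient of some $ZT$.

The map in part 3 is well defined by 4.1.4 and injective by Theorem 5.2.1. For surjectivity, let $J$ be of abelian type and write $J=J_\Psi$ with $\Psi\in\mathcal H_n(K)$. We must replace $K$ by $k$.

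By 2.1.3, $\mathbf T_J$ is over $k$. So $k$-linearly independent morphisms $\mathbf 1\to ZT$ define a monomorphism $\mathbf 1^m\to ZT$. Their images under the exact functor $\mathbf T_J\to\mathsf{Ver}_{p^n}(K)$ are then $K$-linearly independent. Thus the kernel of $F_\Psi$ on $\mathsf{Tilt}\,G_K$ is $K\otimes_kJ$, which is stable under $\mathrm{Aut}(K/k)$.

By Theorem 5.2.1 over $K$, the $G(K)$-orbit of $\Psi$ is stable under $\mathrm{Aut}(K/k)$. This constructible set is therefore defined over $k$, and it has a $k$-point $\Psi_0$. Then $J=J_{\Psi_0}$. ∎

## 6. General linear groups

### 6.1. Examples

**Corollary 6.1.1.** *For every prime $p$, the tensor ideals of abelian type in $\mathsf{Tilt}\,GL_N$ are in bijection with the pairs $(V,n)$, where $n\geq 1$ and $V$ is an $N$-dimensional $SL_2$-module with weights less than $p^n$. Pairs are taken up to isomorphism and the relation $(V,n)\sim(V^{(1)},n+1)$.*

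*Proof.* The highest weight of $V\otimes V^*$ is twice that of $V$, so this is Theorem A(3). ∎

For $N=2$, the pairs are represented by $(k^2,1)$ and $(L(1),n)$ for $n\geq 1$. They give the zero ideal and the chain of [Co1].

**Example 6.1.2.** We have $F_\Psi(T)=0$ if and only if the tilting module $S\otimes\Psi^*T$ is negligible. So the objects contained in $J_\Psi$ depend only on $n$ and the character of $V$.

For $0\le i\le3$, let $L_i=L(2p-2)^{(i)}$. Twisting the Weyl module of highest weight $2p-2$ gives a non-zero class $\epsilon_i\in\mathrm{Ext}^1(L_i,k)$. For pairwise independent vectors $v_0,\dots,v_3\in k^2$, the classes $v_i\otimes\epsilon_i$ define an extension
$$0\to k^2\to V\to L_0\oplus L_1\oplus L_2\oplus L_3\to0.$$
The cross-ratio of the four lines $kv_i$ is an invariant of $V$. Taking $n=5$, we obtain a one-parameter family of distinct ideals of abelian type in $\mathsf{Tilt}\,GL_{8p-6}$, all containing the same objects.

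### 6.2. The oriented Brauer category

Recall that $\mathcal{OB}_\delta$ is the free rigid symmetric $k$-linear category on an object $X$ of dimension $\delta$, and that $\mathrm{End}(X^{\otimes d})=k\mathfrak S_d$. Results like the following lemma are familiar from Kemer's work on polynomial identities [Ke]. We include a proof.

**Lemma 6.2.1.** *Every non-zero tensor ideal $J$ in $\mathcal{OB}_\delta$ contains an antisymmetriser.*

*Proof.* By adjunction, $J$ contains a non-zero element of some $k\mathfrak S_d$. We may assume that it involves the longest permutation. Modulo $J$, a permutation with a decreasing subsequence of length $d$ is then a combination of lexicographically smaller ones. At most $(d-1)^{2M}$ elements of $\mathfrak S_M$ have no such subsequence, so $\dim k\mathfrak S_M/J\le(d-1)^{2M}$.

The antisymmetriser spans the socle of the projective cover of the sign module inside $k\mathfrak S_M$. If it is not in $J$, this projective module embeds in $k\mathfrak S_M/J$. Its dimension equals that of the projective cover of the trivial module.

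Take $m=p^r-1$ and $M=m^2$. The Specht module of the $m\times m$ square has a trivial submodule [Jm, Theorem 24.4]. By Brauer reciprocity and the hook formula, the projective cover has dimension at least $M!/(2m)^M\ge(m/2e)^M$. For large $r$, this exceeds $(d-1)^{2M}$. ∎

*Proof of Theorem B.* Let $J$ be a non-zero prime ideal. By Lemma 6.2.1, it contains the antisymmetriser on $M$ strands for some $M$. Its trace $\delta(\delta-1)\cdots(\delta-M+1)$ must vanish, so $\delta\in\mathbb F_p$. Choose $N\ge M$ with residue $\delta$.

The functor $\mathcal{OB}_\delta\to\mathsf{Tilt}\,GL_N$ is full, and its kernel is generated by the antisymmetriser on $N+1$ strands [DP]. So $J$ is a prime ideal in a full rigid monoidal subcategory $\mathbf a_0\subset\mathsf{Tilt}\,GL_N$. By fullness and 1.1.2, the tensor ideal it generates in $\mathsf{Tilt}\,GL_N$ meets $\mathbf a_0$ in $J$. Let $J'$ be maximal among the tensor ideals with this property.

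We claim that $J'$ is prime. Take $f,g\notin J'$. Adjoining $f$, respectively $g$, to $J'$ gives an ideal containing a morphism $f_0$, respectively $g_0$, of $\mathbf a_0$ outside $J$. If $f\otimes g\in J'$, then $f_0\otimes g_0\in J$, a contradiction.

By Theorem A(2), $J'=J_\Psi$ for some $\Psi$. Thus $J$ is the kernel of $\mathcal{OB}_\delta\to\mathsf{Tilt}\,GL_N\to\mathsf{Ver}_{p^n}(K)$. ∎
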